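\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\title[Brun--Titchmarsh via Cancelling Boundary Deficits]
{An Unbounded Gain in the Brun--Titchmarsh Inequality via Cancelling Boundary Deficits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi(x)$ be the number of primes up to $x$. We show that
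\[
\pi(x+y)-\pi(x)\le\frac{2y}{\log y+\frac1{100}\log\log y}
\]
for all $x\ge0$ and all $y$ beyond an absolute constant, with corresponding
bounds for arithmetic progressions and admissible sets. The best earlier bound
valid for every $x$ had the constant $3.53$ in place of the unbounded term. We
run a smoothed Selberg sieve with moduli larger than the length of the
interval. The boundary deficits of these moduli cannot be controlled one at a
time, but their weighted sum is small wherever the interval lies. This follows
from the estimate
$\sum_{n\le X}\mu(n)e^{2\pi i\alpha/n}\ll X(\log X)^{-1/80}$, which we prove
uniformly for all real $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For coprime integers $b$ and $q\ge1$, let $\pi(x;q,b)$ count the primes
$p\le x$ with $p\equiv b\pmod q$. A finite set of integers is
\emph{admissible} if it misses a residue class modulo every prime.

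How many primes can an interval of length $y$ contain? On the side of examples,
the interval $(0,y]$ contains $(1+o(1))y/\log y$ primes. Hensley and Richards
\cite{HR} constructed admissible sets of length $y$ with at least
$\pi(y)+(\log2-o(1))y/(\log y)^2$ elements.

Upper bounds that hold for every position of the interval come from sieves.
Titchmarsh \cite{Titchmarsh} obtained the correct order of magnitude by Brun's
method, and Selberg's sieve gives the leading factor $2$. The later results
have the form
\begin{equation}\label{eq:BT}
\pi(x+y;q,b)-\pi(x;q,b)\le\frac{2y}{\varphi(q)\bigl(\log(y/q)+C\bigr)}
\qquad(x\ge0).
\end{equation}
Montgomery and Vaughan \cite{MV} proved \eqref{eq:BT} with $C=0$ for all
$y>q$, and with $C=5/6$ for large $y/q$. The factor $2$ reflects the parity
obstruction and has not been lowered in this generality. Attention has
therefore turned to $C$, which determines the second-order term.

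\begin{problem}\label{prob}
Does \eqref{eq:BT} hold for every constant $C$, once $y/q$ is large in terms
of $C$ alone?
\end{problem}

For $q=1$ and large $y$, Selberg \cite{Selberg} reached $C=2.81$. Ramar\'e and
Schlage-Puchta \cite{RS} combined the large sieve with Selberg's sieve to prove
\[
\pi(x+y)-\pi(x)\le\frac{2y}{\log y+3.53},
\]
and we know of no larger value. Yamada \cite{Yamada} obtained $C=0.8601$ in the
full range $y>q$. Stronger bounds are known when the position of the interval
is restricted \cite{Motohashi,Iwaniec,Maynard}. Granville \cite{Granville}
showed that Siegel zeros would produce admissible sets of length $y$ with
$(2+o(1))y/\log y$ elements. The recent exclusion of such zeros
\cite{OAISiegel} removes that construction, but does not by itself supply an
upper bound, and we do not use it.

We answer Problem~\ref{prob} affirmatively, with an explicit rate.

\begin{theorem}\label{thm:main}
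There is an absolute constant $N_0$ such that, whenever $x\ge0$, $(b,q)=1$ and
$y\ge N_0q$,
\[
\pi(x+y;q,b)-\pi(x;q,b)\le
\frac{2y}{\varphi(q)\bigl(\log(y/q)+\frac1{100}\log\log(y/q)\bigr)}.
\]
Moreover, for $N\ge N_0$, every admissible subset of $\{1,\ldots,N\}$ has at
most $2N/(\log N+\frac1{100}\log\log N)$ elements.
\end{theorem}

The arithmetic input is the following estimate, where $e(x)=e^{2\pi ix}$. It
places no restriction on the size of $\alpha$. We are not aware of an earlier
bound $o(X)$ with this uniformity.

\begin{theorem}\label{thm:mobius}
Uniformly for $X\ge1$ and $\alpha\in\R$,
\[
\sum_{n\le X}\mu(n)\,e\!\left(\frac{\alpha}{n}\right)
\ll\frac{X}{(\log 2X)^{1/80}}.
\]
\end{theorem}

Our sieve argument resembles the vector-valued smoothing method of Hou and Zhao
\cite{HZ}. They improved the second-order term for Sidon sets by admitting
kernels that each violate a boundary condition, and asking only that the
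boundary deficits cancel in a weighted sum. We work with
Selberg's sieve. Our kernels are indicators of progressions, including some
whose modulus exceeds the length of the interval. Theorem~\ref{thm:transfer}
turns cancellation among their deficits into a sieve bound, while
Proposition~\ref{prop:bottleneck} shows that treating the deficits separately
gives only a bounded $C$. In \cite{HZ} the cancellation is checked by a finite
computation. Here it must be proved for every position of the interval.

Two sources should be credited. Cancellation among sieve remainders was
exploited by Motohashi \cite{Motohashi} and Iwaniec \cite{Iwaniec} for
intervals in restricted position. The closest precedent for
Section~\ref{sec:models} is the work of OpenAI on Jacobsthal's function
\cite{OAIJacobsthal}, which concerns the lower-bound sieve and draws on
\cite{Gallagher,HV,Walsh}. We take from it the following plan: after the data
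at small primes are fixed, a discrepancy confines certain residues to short
lists; this forces alignment with one of a few rationals; and a variance
estimate removes the rationals of large height. Our version treats exponential
sums. It samples the auxiliary primes at random, which lets us save a power of
$\log X$, and it replaces polynomial interpolation by a count of pairs. The
remaining rationals are handled by Hal\'asz's theorem. No result of \cite{HZ}
or \cite{OAIJacobsthal} is assumed.

Section~\ref{sec:smoothing} reduces the sieve bound to
Theorem~\ref{thm:mobius}. Section~\ref{sec:models} introduces rational models
for the phase $\alpha/n$ and proves three estimates about them.
Section~\ref{sec:completion} assembles these estimates and proves both
theorems.

\section{Sieve smoothing theorem}\label{sec:smoothing}

For a large integer $N$ and a real number $z\ge2$, put
\[
S(N,z):=\max_{a\in\Z}\,
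\#\{1\le n\le N:\ p\nmid a+n\text{ for every prime }p\le z\}.
\]
By the Chinese remainder theorem, this is the largest size of a subset of
$\{1,\ldots,N\}$ that misses a class modulo each prime $p\le z$.

In this section $L=\log N$ and $H=N/L$. The \emph{boundary weight} $w$ is the
continuous function that equals $1$ on $[0,N]$, vanishes outside $[-H,N+H]$,
and is linear on the two remaining intervals. Its integral is $N+H$. The
\emph{mixing weights} are
\[
\lambda_d:=\mu(d)\frac{\log(z/d)}{\log z}\quad(d\le z),
\qquad\lambda_d:=0\quad(d>z).
\]
The \emph{boundary deficit} of a modulus $\ell$ is
\[
\Delta_\ell(a):=\sum_{\substack{n\in\Z\\ \ell\mid a+n}}w(n)-\frac{N+H}{\ell}.
\]
Define the \emph{kernel energy} and the \emph{boundary cost} by
\[
G(z):=\sum_{d,f}\frac{\lambda_d\lambda_f}{[d,f]},
\qquad
\mathcal B(a):=\sum_{d,f}\lambda_d\lambda_f\,\Delta_{[d,f]}(a).
\]
Graham \cite{Graham} proved that
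\[
\sum_{n\le Y}\Bigl(\sum_{d\mid n,\ d\le z}\mu(d)\log\frac zd\Bigr)^2
=Y\log z+O(Y)\qquad(Y\ge z).
\]
Dividing by $Y(\log z)^2$ and letting $Y\to\infty$ gives
\begin{equation}\label{eq:G}
G(z)=\frac1{\log z}+O\!\left(\frac1{(\log z)^2}\right).
\end{equation}

\begin{theorem}\label{thm:transfer}
Fix $0<\kappa<\theta\le1$, and suppose that
\begin{equation}\label{eq:hyp}
\sum_{n\le X}\mu(n)e(\alpha/n)\ll X(\log2X)^{-\theta}
\end{equation}
uniformly for $X\ge1$ and $\alpha\in\R$. If $z^2=N(\log N)^\kappa$, then
\[
S(N,z)\le\frac{2N}{\log N+\kappa\log\log N}
+O\!\left(\frac N{(\log N)^2}\right).
\]
\end{theorem}

\begin{proof}
The quantity $w(n)\bigl(\sum_{d\mid a+n}\lambda_d\bigr)^2$ is nonnegative. It
equals $1$ if $1\le n\le N$ and no prime $p\le z$ divides $a+n$. Summing over
$n$ and expanding the square, we get
\begin{equation}\label{eq:master}
S(N,z)\le(N+H)G(z)+\max_a|\mathcal B(a)|.
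\end{equation}
By \eqref{eq:G}, the first term is $N/\log z+O(NL^{-2})$. It therefore suffices
to prove $\mathcal B(a)\ll NL^{-2}$ uniformly in $a$.

Poisson summation and an integration by parts give
\[
\Delta_\ell(a)=\sum_{h\ne0}\frac1{2\pi ih}
\int_\R w'(x)\,e\!\left(-\frac{h(x+a)}{\ell}\right)dx.
\]
Here $\int|w'|=2$, and each integral is $O(\ell/(H|h|))$. For $\ell\le z^2$ we
have $\ell/H\le L^2$, so the terms with $|h|>L^3$ contribute $O(1/L)$. Also
$\sum_d|\lambda_d|\le z/\log z$, because $\sum_{n\le Y}\log(Y/n)\le Y$. Hence
\begin{equation}\label{eq:cost}
\mathcal B(a)\ll(\log L)\sup_{\alpha\in\R}
\Bigl|\sum_{d,f}\lambda_d\lambda_f\,e\!\left(\frac\alpha{[d,f]}\right)\Bigr|
+\frac{z^2}{L^3}.
\end{equation}

Integrating \eqref{eq:hyp} against $dX/X$ shows that, for $1\le j\le z$ and
$\beta\in\R$,
\begin{equation}\label{eq:logweight}
\sum_{n\le z/j}\mu(n)\log\Bigl(\frac z{jn}\Bigr)e(\beta/n)
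\ll\frac zj\Bigl(\log\frac{2z}j\Bigr)^{-\theta}
\ll\frac{z}{j^{1/2}L^\theta}.
\end{equation}
For the last step, treat $j\le\sqrt z$ and $j>\sqrt z$ separately.

Fix a squarefree $f$. Each squarefree $d$ is uniquely $gd'$ with $g\mid f$ and
$(d',f)=1$, and then $[d,f]=fd'$. Comparing Euler products gives
\[
\mu(d')\mathbf 1_{(d',f)=1}=\sum_{\substack{kn=d'\\ k\mid f^\infty}}\mu(n),
\]
where $k\mid f^\infty$ means that every prime factor of $k$ divides $f$. By
\eqref{eq:logweight},
\begin{align*}
\sum_d\lambda_d\,e\!\left(\frac\alpha{[d,f]}\right)
&=\frac1{\log z}\sum_{g\mid f}\mu(g)\sum_{k\mid f^\infty}
\sum_{n\le z/(gk)}\mu(n)\log\Bigl(\frac z{gkn}\Bigr)
e\!\left(\frac\alpha{fkn}\right)\\
&\ll\frac z{L^{1+\theta}}\prod_{p\mid f}\frac{1+p^{-1/2}}{1-p^{-1/2}}
\le\frac z{L^{1+\theta}}\sum_{g\mid f}\frac{7^{\omega(g)}}{g^{1/2}}.
\end{align*}
Since $\sum_{f:\,g\mid f}|\lambda_f|\le z/(g\log z)$ and
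$\sum_g7^{\omega(g)}g^{-3/2}$ converges, the supremum in \eqref{eq:cost} is
$O(z^2L^{-2-\theta})$. We conclude that
\[
\mathcal B(a)\ll NL^{\kappa-\theta-2}\log L+NL^{\kappa-3}\ll NL^{-2}.
\qedhere
\]
\end{proof}

The proof needs the deficits to be summed with their signs. If each one is
replaced by its worst value, the gain disappears.

\begin{proposition}\label{prop:bottleneck}
Uniformly for $N^{1/4}\le z\le N$,
\[
(N+H)G(z)+\sum_{d,f}|\lambda_d\lambda_f|\max_a|\Delta_{[d,f]}(a)|
\ge\frac{2N}{L}-O\!\left(\frac N{L^2}\right).
\]
\end{proposition}

\begin{proof}
Put $K=z^2/N$. By \eqref{eq:G} and convexity, the first term is at least
$2N/L-(2\log K+O(1))N/L^2$. This settles the case $K\le16$. For $K>16$,
consider the $\gg z^2$ coprime pairs of squarefree $d,f\in(z/2,3z/4]$. Each has
$|\lambda_d\lambda_f|\gg L^{-2}$ and $df>4N$, so $\Delta_{df}(0)\ge1/2$. The
second term is thus at least $cKN/L^2$ for an absolute $c>0$, and
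$cK-2\log K$ is bounded below.
\end{proof}

\section{Rational models for reciprocal phases}\label{sec:models}

Throughout this section, $a$ is an arbitrary integer and $X$ is sufficiently
large. All implied constants are absolute, and all $o(1)$ terms are uniform in
$a$. A bar denotes an inverse modulo the denominator of the fraction in which
it appears.

\subsection{Parameters and models}

From now on,
\[
L:=\log X,\qquad\delta:=L^{-1/70},\qquad
\sigma:=\frac{\delta^4}{\log L},\qquad Q:=\delta^{-13}.
\]
Let $U_0,U_1,R_1$ be the least powers of two that are at least $L^{10}$,
$L^{10/\delta}$, $L^{10/\delta^2}$, respectively. The letters $U$ and $R$
denote powers of two with
\[
U_0\le U<U_1,\qquad U_1^2\le R<R_1.
\]
Let $\cP_U$ and $\cP_R$ be the sets of primes in $(U,2U]$ and $(R,2R]$. Their
sizes satisfy $P_U\asymp U/\log U$ and $P_R\asymp R/\log R$, and both exceed
$L^9$. Put $M:=X/(UR)$. Since $\log R_1\ll\delta^{-2}\log L$, we have
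$R_1=X^{o(1)}$ and $M=X^{1-o(1)}$.

For a reduced fraction $\rho=s/v$ with $v\ge1$, set
\[
B_\rho:=va-s.
\]
Then $(B_\rho,v)=1$. The value $B_\rho=0$ is allowed. If
$\rho'=s'/v'\ne\rho$, then
\begin{equation}\label{eq:det}
v'B_\rho-vB_{\rho'}=vs'-v's\ne0.
\end{equation}
Let $\cL_U$ consist of the fractions with $v\le X$ and $|s|\le X^2$ for which
at least $\sigma P_U$ primes of $\cP_U$ divide $B_\rho$.

A \emph{$U$-model} is a pair $(\rho,k)$, with $k$ a positive integer, such that
\[
\rho=s/v\in\cL_U,\qquad(k,B_\rho)=1,\qquad
vk\le X^{1/20},\qquad|\rho|\le X^{21/20}.
\]
A \emph{model} is a $U$-model for some $U$. It is \emph{major} if $vk\le Q$ and
$|\rho|\le QX$. Its \emph{class} is
\[
\cN(\rho,k):=\{kn:\ n\ge1,\ n\mid B_\rho\}.
\]
Every divisor $n$ of $B_\rho$ is coprime to $vk$. Since $a=\rho+B_\rho/v$, we
have
\begin{equation}\label{eq:phase}
e\!\left(\frac a{knj}\right)
=e\!\left(\frac\rho{knj}+\frac{B_\rho\overline n}{vkj}\right)
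\qquad\text{if }n\mid B_\rho\text{ and }(n,j)=1.
\end{equation}
On a class, the phase is thus a smooth function of $n$ plus a periodic one.

\begin{lemma}\label{lem:count}
The following statements hold.
\begin{enumerate}
\item[(a)] $|\cL_U|\le2/\sigma$ for every $U$.
\item[(b)] There are at most $L$ major models, and the sum of $1/k$ over them
is $O(\delta^{-5}(\log L)^3)$.
\item[(c)] At most $X^{o(1)}$ integers lie in the classes of two different
major models.
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct $\rho,\rho'\in\cL_U$, the integer in \eqref{eq:det} has absolute
value at most $2X^3$. So at most $L$ primes of $\cP_U$ divide both $B_\rho$ and
$B_{\rho'}$. If $\cL_U$ had $J=\lceil2/\sigma\rceil$ distinct members,
inclusion--exclusion would give $P_U\ge J\sigma P_U-J^2L>P_U$. This proves (a).

There are $O(\delta^{-1}\log L)$ values of $U$, and hence
$O(\delta^{-5}(\log L)^2)$ fractions in all. Each occurs in major models only
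with $k\le Q$. This proves (b).

If $n\in\cN(\rho,k)$, then $k$ is the largest divisor of $n$ coprime to
$B_\rho$. Thus two different models $(\rho,k)$ and $(\rho',k')$ whose classes
contain $n$ have $\rho\ne\rho'$. By \eqref{eq:det}, $n$ then divides
$kk'(vs'-v's)$, a nonzero integer of size $X^{O(1)}$. The divisor bound and (b)
give (c).
\end{proof}

\subsection{The inverse step}

For $m\le M$ and $u\in\cP_U$, write
\[
A(m,u):=\frac1{P_R}\sum_{\substack{r\in\cP_R\\ mur\le X}}
e\!\left(\frac a{mur}\right).
\]

\begin{proposition}\label{prop:inverse}
Let $\cM$ be the set of squarefree $m\le M$ that lie in the class of no
$U$-model. Then
\[
\sum_{m\in\cM}\sum_{u\in\cP_U}|A(m,u)|\le7\delta MP_U.
\]
\end{proposition}

\begin{proof}
Write $a=mc_m+b_m$ with $c_m\in\Z$ and $0\le b_m<m$. For $j\in\Z/u\Z$, define
\begin{align*}
K_r(m,u,j)&:=\mathbf 1_{mur\le X}\;
e\!\left(\frac{c_m\overline u}r+\frac{j\overline r}u\right),\\
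F(m,u,j)&:=\frac1{P_R}\sum_{r\in\cP_R}K_r(m,u,j).
\end{align*}
Since $\overline u/r+\overline r/u\equiv1/(ur)\pmod1$ and
$0\le b_m/(mur)<1/(UR)$,
\[
|A(m,u)-F(m,u,c_m)|\le\frac{2\pi}{UR}\le\delta.
\]
Call $(m,u)\in\cM\times\cP_U$ \emph{large} if $|F(m,u,c_m)|\ge3\delta$. As
$|A(m,u)|\le1$, the proposition follows if fewer than $3\delta MP_U$ pairs are
large. Assume the contrary.

Because $u\le R^{1/2}$, the known case $C=0$ of \eqref{eq:BT} shows that each
class modulo $u$ contains $O(P_R/u)$ primes of $\cP_R$. Orthogonality therefore
gives
\begin{equation}\label{eq:parseval}
\sum_{j\bmod u}|F(m,u,j)|^2
\le\frac u{P_R^2}\,\#\{(r,r')\in\cP_R^2:\ u\mid r-r'\}\ll1.
\end{equation}

\smallskip
\emph{Step 1: a short list of kernels.}
Let $t=\lceil\delta^{-4}\rceil$. Choose $r_1,\ldots,r_t$ independently and
uniformly from $\cP_R$, and put $\widetilde F=t^{-1}\sum_iK_{r_i}$. Apply
Hoeffding's inequality to the real and imaginary parts. For fixed $(m,u)$, the
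bound
\begin{equation}\label{eq:approx}
\max_{j\bmod u}|\widetilde F(m,u,j)-F(m,u,j)|\le\delta
\end{equation}
fails with probability at most $4U_1\exp(-t\delta^2/8)$. This is at most
$\delta$, since $\log U_1\ll\delta^{-1}\log L$. Fix $r_1,\ldots,r_t$ so that
\eqref{eq:approx} fails for at most $\delta MP_U$ pairs.

Call a large pair \emph{good} if it satisfies \eqref{eq:approx}. There are at
least $2\delta MP_U$ good pairs. Hence at least $\delta M$ integers $m\in\cM$
belong to at least $\delta P_U$ good pairs each.

The function $\widetilde F(m,\cdot,\cdot)$ is determined by the residues
$c_m\bmod r_i$ and the integer $\min\{\lfloor X/m\rfloor,4UR\}$. The number of
possibilities is at most
\[
R_1^{t+2}=\exp\bigl(O(\delta^{-6}\log L)\bigr)=X^{o(1)}.
\]
Among the integers just found, we may therefore select a set $\cM_1$ with
$|\cM_1|\ge MX^{-o(1)}$ on which $\widetilde F(m,u,j)=\widetilde F(u,j)$ does
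not depend on $m$.

\smallskip
\emph{Step 2: many common residues.}
For $m\in\cM_1$, let
\[
E_m:=\{(u,\,c_m\bmod u):\ (m,u)\text{ is good}\},
\qquad\Omega:=\bigcup_{m\in\cM_1}E_m.
\]
Every $(u,j)\in\Omega$ has $|\widetilde F(u,j)|\ge2\delta$. If $u$ occurs in
$\Omega$, fix $m^*\in\cM_1$ with $(m^*,u)$ good. Then
$|F(m^*,u,j)|\ge\delta$ whenever $(u,j)\in\Omega$, and \eqref{eq:parseval}
leaves $O(\delta^{-2})$ values of $j$. Thus $|\Omega|\ll\delta^{-2}P_U$. Since
$|E_m|\ge\delta P_U$, the Cauchy--Schwarz inequality yields
\[
\sum_{m,m'\in\cM_1}|E_m\cap E_{m'}|
\ge\frac1{|\Omega|}\Bigl(\sum_{m\in\cM_1}|E_m|\Bigr)^2
\gg\delta^4P_U|\cM_1|^2.
\]
Recall that $\sigma=o(\delta^4)$. We can therefore fix $m\in\cM_1$ such that
$|E_m\cap E_{m'}|\ge2\sigma P_U$ for $\gg\delta^4|\cM_1|$ values $m'\ne m$.

\smallskip
\emph{Step 3: a line with many lattice points.}
For each such $m'$, the line through $(m,b_m)$ and $(m',b_{m'})$ meets the
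vertical axis at height
\[
\rho=\frac{m'b_m-mb_{m'}}{m'-m}=\frac sv,
\]
where $v\mid m'-m$ and $|s|\le X^2$. Direct substitution gives
\[
\frac{m'-m}{v}\,B_\rho=(m'-m)(a-\rho)=mm'(c_m-c_{m'}).
\]
At least $2\sigma P_U$ primes of $\cP_U$ divide $c_m-c_{m'}$, and at most $L$
of them divide $m'-m$. The others divide $B_\rho$, so $\rho\in\cL_U$.

By Lemma~\ref{lem:count}(a), one fraction $\rho$ arises from at least
$MX^{-o(1)}$ values of $m'$. The corresponding lattice points $(m',b_{m'})$ lie
in $[0,M]^2$, on the line through $(0,\rho)$ and $(m,b_m)$. Let $(D,D')$, with
$D\ge1$, be the primitive integer direction of this line. Consecutive lattice
points on it differ by $(D,D')$, so $\max\{D,|D'|\}\le X^{o(1)}$. From
$D\rho=Db_m-D'm$ we obtain $v\mid D$, $|\rho|\le X^{1+o(1)}$, and
\[
\frac Dv\,B_\rho=D(a-\rho)=m(Dc_m+D').
\]
Put $k=m/(m,B_\rho)$. As $m$ is squarefree, $k$ is coprime to $B_\rho$, and so
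$k\mid D/v$. Thus $(\rho,k)$ is a $U$-model whose class contains $m$. This
contradicts $m\in\cM$.
\end{proof}

\subsection{Cancellation inside a class}

\begin{lemma}\label{lem:minor}
Let $(\rho,k)$ be any model, let $u\in\cP_U$ and $\cQ\subseteq\cP_R$, and put
\[
\Sigma:=\sum_{\substack{m\in\cN(\rho,k)\\ m\le M,\ u\nmid m}}
\Bigl|\sum_{\substack{r\in\cQ,\ r\nmid m\\ mur\le X}}
e\!\left(\frac a{mur}\right)\Bigr|.
\]
\begin{enumerate}
\item[(a)] If the model is not major, then
\[
\Sigma\ll\frac{MP_R}k
\left(\frac{(\log R)^{1/2}}{\max\{Q,k\}^{0.49}}+L^{-4}\right).
\]
\item[(b)] If $ur\nmid B_\rho$ for every $r\in\cQ$, then
$\Sigma\ll MP_RL^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $B=B_\rho$ and $q=vk$, so that $(B,q)=1$. We may assume that neither $u$
nor any $r\in\cQ$ divides $k$. For $m=kn$ with $n\mid B$, the conditions
$u\nmid m$ and $r\nmid m$ then amount to $(n,qur)=1$. Insert \eqref{eq:phase}
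with $j=ur$, extend the outer sum to all $n\le M/k$, and apply the
Cauchy--Schwarz inequality. This gives
\[
\Sigma^2\le\frac Mk\sum_{r,r'\in\cQ}|V(r,r')|,\qquad
V(r,r'):=\sum_{\substack{n\le M'\\(n,\ell)=1}}
e\!\left(\frac\xi n+\frac{Bh\overline n}\ell\right),
\]
where
\[
h=r'-r,\qquad\ell=qurr',\qquad\xi=\frac{\rho h}{kurr'},\qquad
M'=\frac X{ku\max\{r,r'\}}.
\]
We have $\ell\le X^{1/10}$, $|\xi|\le X^{21/20}$ and $X^{9/10}\le M'\le M/k$.

The function $e(\xi/x)$ has total variation $O(X^{3/10})$ on $x\ge X^{3/4}$.
Estimate the terms $n\le X^{3/4}$ trivially, and compare the remaining sum in
each class modulo $\ell$ with an integral. The result is
\[
V(r,r')=\frac1\ell\sum_{\substack{j\bmod\ell\\(j,\ell)=1}}
e\!\left(\frac{Bhj}\ell\right)\int_0^{M'}e(\xi/x)\,dx+O(X^{3/4}).
\]
Let $\ell^*$ be the reduced denominator of $Bh/\ell$. The Ramanujan sum above
has absolute value at most $\varphi(\ell)/\varphi(\ell^*)$. By the first
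derivative test, the integral is $O(\min\{M',M'^2/|\xi|\})$. Bounding the terms
$r=r'$ trivially, we obtain
\begin{equation}\label{eq:variance}
\Sigma^2\ll\Bigl(\frac{MP_R}k\Bigr)^2(W+L^{-9}),\qquad
W:=\frac1{P_R^2}\sum_{\substack{r,r'\in\cQ\\ r\ne r'}}
\frac1{\varphi(\ell^*)}\min\Bigl\{1,\frac{RX}{|\rho h|}\Bigr\}.
\end{equation}
The minimum is read as $1$ when $\rho=0$.

Suppose that $q_0\mid qu$ and $(q_0,B)=1$. Then $q_0/(q_0,h)$ divides $\ell^*$.
For fixed $r$, the values of $h$ are distinct and satisfy $0<|h|\le R$. Using
$g\,\varphi(q_0/g)\ge\varphi(q_0)$ for $g\mid q_0$, we find
\begin{equation}\label{eq:q0}
W\le\frac1{P_R}\sum_{g\mid q_0}\frac{2R}{g\,\varphi(q_0/g)}
\ll\frac{\tau(q_0)}{\varphi(q_0)}\log R,
\end{equation}
where $\tau$ is the divisor function.

We now prove (a). If $q>Q$, then \eqref{eq:q0} with $q_0=q$ gives
$W\ll q^{-0.98}\log R$, and $q\ge\max\{Q,k\}$. Otherwise $k\le Q$ and
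$|\rho|>QX$, so
\[
W\le\frac2{P_R}\sum_{1\le h\le R}\min\Bigl\{1,\frac R{Qh}\Bigr\}
\ll\frac{\log Q}Q\log R\ll Q^{-0.98}\log R.
\]
In both cases (a) follows from \eqref{eq:variance}.

For (b), suppose first that $u\nmid B$. Then \eqref{eq:q0} with $q_0=u$ gives
$W\ll L^{-9}$. If $u\mid B$, then each $r\in\cQ$ divides neither $B$ nor
$r'-r$ for $r'\ne r$. Hence $r\mid\ell^*$ and $W\ll1/R$. Again
\eqref{eq:variance} completes the proof.
\end{proof}

\subsection{Major models}

The signs of $\mu$ are needed only for the major models. We use Hal\'asz's
theorem in the following form \cite[Chapter~III.4]{Tenenbaum}. If $f$ is
multiplicative, $|f|\le1$, and $y,T\ge2$, then
\begin{equation}\label{eq:halasz}
\frac1y\Bigl|\sum_{n\le y}f(n)\Bigr|
\ll(1+\mathcal D)e^{-\mathcal D}+T^{-1/2},\qquad
\mathcal D:=\min_{|t|\le T}\sum_{p\le y}
\frac{1-\operatorname{Re}\bigl(f(p)p^{-it}\bigr)}p.
\end{equation}

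\begin{lemma}\label{lem:major}
Every major model satisfies
\[
\sum_{\substack{n\le X\\ n\in\cN(\rho,k)}}\mu(n)e(a/n)
\ll\frac Xk\,Q^{3/2}L^{-2/5}\log L.
\]
\end{lemma}

\begin{proof}
Put $q=vk\le Q$ and $g(n)=\mu(n)\mathbf 1_{n\mid B_\rho}$. This function is
multiplicative and supported on integers coprime to $q$. We first show that,
for every character $\chi$ modulo $q$,
\begin{equation}\label{eq:twist}
\sum_{n\le y}g(n)\chi(n)\ll yL^{-2/5}\qquad(X^{1/2}\le y\le X).
\end{equation}
Since $g(p)\in\{0,-1\}$, we have
\[
1-\operatorname{Re}\bigl(g(p)\chi(p)p^{-it}\bigr)
\ge\tfrac12\Bigl(1+\operatorname{Re}\bigl(\chi(p)p^{-it}\bigr)\Bigr)\ge0.
\]
Let $Y=\exp(L^{1/10})$ and $|t|\le L$, so that $q,|t|\le(\log Y)^{10}$. The
Siegel--Walfisz theorem and partial summation give
\[
\operatorname{Re}\sum_{Y<p\le y}\frac{\chi(p)}{p^{1+it}}
=\mathbf 1_{\chi\text{ principal}}
\int_{\log Y}^{\log y}\frac{\cos(tx)}x\,dx+O(1).
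\]
The integral is bounded below by an absolute constant. Moreover,
$\sum_{Y<p\le y}1/p=\frac9{10}\log L+O(1)$. Thus \eqref{eq:halasz} applies
with $T=L$ and $\mathcal D\ge\frac9{20}\log L-O(1)$, which proves
\eqref{eq:twist}.

By \eqref{eq:phase} with $j=1$, the sum in the lemma equals
\[
\mu(k)\sum_{n\le X/k}g(n)\,e\!\left(\frac\rho{kn}\right)
e\!\left(\frac{B_\rho\overline n}q\right).
\]
The terms $n\le X/(kL)$ contribute $O(X/(kL))$. Expand the last factor in
characters modulo $q$. By Parseval's identity, the absolute values of the
coefficients sum to at most $q^{1/2}$. For each character, partial summation
and \eqref{eq:twist} bound the remaining sum by a constant multiple of
\[
L^{-2/5}\left(\frac Xk+\frac{|\rho|}k\int_{X/(kL)}^{X/k}\frac{dy}y\right)
\ll\frac Xk\,QL^{-2/5}\log L.
\qedhere
\]
\end{proof}

\section{The M\"obius estimate and completion of the proof}
\label{sec:completion}

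\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
We may assume that $X$ is large. Replacing $\alpha$ by
$a=\lfloor\alpha\rfloor$ changes the sum by $O(L)$. We keep the notation of
Section~\ref{sec:models}.

Let $\cN^*$ be the union of the classes of the major models. Since
$\delta^{-5}Q^{3/2}=L^{7/20}$, Lemmas~\ref{lem:count} and~\ref{lem:major} give
\begin{equation}\label{eq:majortotal}
\sum_{\substack{n\le X\\ n\in\cN^*}}\mu(n)e(a/n)
\ll XL^{-1/20}(\log L)^4+X^{o(1)}\ll\delta X.
\end{equation}

Put $\Phi(n)=e(a/n)\mathbf 1_{n\notin\cN^*}$. We extract two primes from $n$
by Ramar\'e's identity, in the manner of \cite{MR}. Let $\mathcal U$ and
$\mathcal R$ be the sets of primes in $(U_0,U_1]$ and $(U_1^2,R_1]$. By the
standard upper-bound sieve, the number of $n\le X$ that lack a prime factor in
at least one of these sets is
\[
\ll X\,\frac{\log U_0}{\log U_1}+X\,\frac{\log U_1}{\log R_1}\ll\delta X.
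\]
Every other squarefree $n$ can be written as $mur$ with $u\in\mathcal U$ and
$r\in\mathcal R$. The number of such representations is
\[
\nu(m):=(1+\omega_{\mathcal U}(m))(1+\omega_{\mathcal R}(m)),
\]
where $\omega_{\mathcal U}$ and $\omega_{\mathcal R}$ count prime factors in
the two sets. Therefore
\[
\sum_{n\le X}\mu(n)\Phi(n)
=\sum_m\frac{\mu(m)}{\nu(m)}\sum_{\substack{u\in\mathcal U\\ u\nmid m}}
\ \sum_{\substack{r\in\mathcal R,\ r\nmid m\\ mur\le X}}\Phi(mur)+O(\delta X).
\]
The triple sum is at most $\sum_{U,R}I(U,R)$ in absolute value, where
\[
I(U,R):=\sum_{m\le M}\mu^2(m)\sum_{\substack{u\in\cP_U\\ u\nmid m}}
\Bigl|\sum_{\substack{r\in\cP_R,\ r\nmid m\\ mur\le X}}\Phi(mur)\Bigr|.
\]
We claim that
\begin{equation}\label{eq:block}
I(U,R)\ll\delta MP_UP_R.
\end{equation}

A major model has $k\le Q<U_0$. Hence, for such a model and $(m,ur)=1$,
\begin{equation}\label{eq:membership}
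mur\in\cN(\rho,k)\iff m\in\cN(\rho,k)\ \text{ and }\ ur\mid B_\rho.
\end{equation}
We divide the values of $m$ into four groups.

First, the integers in two or more major classes contribute at most
$X^{o(1)}P_UP_R$, by Lemma~\ref{lem:count}(c).

Second, suppose that $m$ lies in exactly one major class $\cN(\rho,k)$. By
\eqref{eq:membership}, the inner sum is that of Lemma~\ref{lem:minor} with
$\cQ=\{r\in\cP_R:ur\nmid B_\rho\}$. Summing part (b) of that lemma over $u$ and
over the major models gives $O(MP_UP_RL^{-3})$.

For all remaining $m$, \eqref{eq:membership} shows that
$\Phi(mur)=e(a/(mur))$. The third group consists of those that lie in the class
of a $U$-model, which cannot be major. By Lemmas~\ref{lem:count}(a)
and~\ref{lem:minor}(a), their contribution divided by $MP_UP_R$ is
\begin{align*}
&\ll\frac1\sigma\sum_{k\le X}\frac1k
\left(\frac{(\log R)^{1/2}}{\max\{Q,k\}^{0.49}}+L^{-4}\right)\\
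&\ll\delta^{-5}Q^{-0.49}(\log L)^3+L^{-2}.
\end{align*}
This is $O(\delta)$, because $\delta^{-5}Q^{-0.49}=\delta^{1.37}$.

The fourth group is contained in the set $\cM$ of
Proposition~\ref{prop:inverse}. Dropping the condition $r\nmid m$ changes each
inner sum by at most $L\le\delta P_R$. That proposition then bounds the
contribution by $O(\delta MP_UP_R)$. This proves \eqref{eq:block}.

Finally, $MP_UP_R\ll X/(\log U\log R)$, and both $\sum_U1/\log U$ and
$\sum_R1/\log R$ are $O(\log L)$. Together with \eqref{eq:majortotal}, this
yields
\[
\sum_{n\le X}\mu(n)e(a/n)\ll\delta X(\log L)^2\ll XL^{-1/80}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:mobius}, we may apply Theorem~\ref{thm:transfer} with
$\theta=1/80$ and $\kappa=1/90$. For $z^2=N(\log N)^{1/90}$, it gives
\begin{equation}\label{eq:final}
S(N,z)\le\frac{2N}{\log N+\frac1{90}\log\log N}
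+O\!\left(\frac N{(\log N)^2}\right).
\end{equation}
Replacing $1/90$ by $1/100$ increases the main term by
$\gg N\log\log N/(\log N)^2$, which absorbs the error for large $N$. This
proves the assertion about admissible sets.

For primes, take $N=\lfloor y/q\rfloor+1$, and let $b'$ be the largest integer
with $b'\le x$ and $b'\equiv b\pmod q$. The primes to be counted have the form
$b'+qn$ with $1\le n\le N$. Let $\mathcal A$ be the set of such $n$ for which
$b'+qn$ is a prime exceeding $z$. It misses a class modulo every prime $p\le z$
with $p\nmid q$.

For each prime $p\mid q$ in turn, delete from the current set its least
populated class modulo $p$. At least $|\mathcal A|\varphi(q)/q$ elements
remain, and they miss a class modulo every $p\le z$. Consequently
\[
\pi(x+y;q,b)-\pi(x;q,b)\le|\mathcal A|+z
\le\frac q{\varphi(q)}\bigl(S(N,z)+z\bigr).
\]
Both the term $z$ and the effect of replacing $N$ by $y/q$ lie within the error
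term of \eqref{eq:final}. The same absorption completes the proof, with $N_0$
independent of $x$, $q$ and $b$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} settles Problem~\ref{prob}. We have not optimized the
coefficient $1/100$ or computed $N_0$. By Theorem~\ref{thm:transfer}, an
exponent $\theta\le1$ in \eqref{eq:hyp} gives every coefficient below $\theta$.

No exponent greater than $1$ is possible. Fix $a$ modulo all primes up to
$X/2$. For a prime $p\in(X/2,X]$, the residue of $a$ modulo $p$ affects only
the term $n=p$ of $\sum_{n\le X}\mu(n)e(a/n)$. Taking $a\equiv0$ for all these
primes, and then $a\equiv(p-1)/2$ for all of them, produces two sums that
differ by $\gg X/\log X$. A power of the logarithm is therefore the correct
type of saving in Theorem~\ref{thm:mobius}.

Our result does not lower the leading factor $2$. Doing so along these lines
would require control of moduli as large as $N^{1+\varepsilon}$. The sampling
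step in Proposition~\ref{prop:inverse} detects only biases larger than a
negative power of $\log X$, so a different inverse argument would be needed.

\section*{Declaration on the use of AI}

This paper was produced by an AI system. None of its proofs depends on machine
computation or ancillary data.

\end{document}
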